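# The Complex Frobenius Theorem at the Threshold of Regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal S$ be an involutive subbundle of the complexified tangent bundle of a manifold, with $\mathcal S+\overline{\mathcal S}$ Lipschitz and involutive. We put $\mathcal S$ in Nirenberg's normal form when it is continuous and of Sobolev class $H^s$, $s>1/2$, and when it is Hölder continuous and of class $H^{1/2}$. We give a continuous counterexample of class $H^{1/2}$. The chart loses no Hölder regularity; in particular it is bi-Lipschitz when $\mathcal S$ is Lipschitz. The main tool is a solution operator for the Beltrami system in several variables that is differentiable with respect to the sup norm of the coefficients.

**Contents:** 1. Introduction, 2. Restriction to the leaves, 3. A parametrix on the ball, 4. The Newlander–Nirenberg theorem with $L^\infty$ dependence on the structure, 5. Structure of the solutions, 6. The complex Frobenius theorem, A. A counterexample of class $C^0\cap H^{1/2}$, B. Optimality of the regularity.

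## 1. Introduction

A subbundle $\mathcal S\subset\mathbb CT\Omega$ is a *complex Frobenius structure* on the smooth manifold $\Omega$ if $\mathcal S+\overline{\mathcal S}=\mathbb C\mathcal E$ for a subbundle $\mathcal E\subset T\Omega$, and both $\mathcal S$ and $\mathcal E$ are involutive. Write
$$
\operatorname{rank}\mathcal S=\ell+m,\qquad \operatorname{rank}\mathcal E=n=\ell+2m,\qquad \dim\Omega=n+d,
$$
so that $\mathcal V=\mathcal S\cap T\Omega$ has rank $\ell$. Nirenberg [Ni] proved that a smooth structure of this kind has local coordinates
$$
\Phi=(t,w,v):\mathcal O\longrightarrow\mathbb R^\ell\times\mathbb C^m\times\mathbb R^d \tag{1.1}
$$
in which $\mathcal S$ is spanned by
$$
\partial/\partial t_1,\dots,\partial/\partial t_\ell,\ \ \partial/\partial\bar w_1,\dots,\partial/\partial\bar w_m. \tag{1.2}
$$
The case $m=0$ is the real Frobenius theorem, and we assume $m\ge1$. The case $\ell=d=0$ is the Newlander–Nirenberg theorem [NN], and for $\ell=0$ one has a Levi-flat CR manifold. We ask how rough $\mathcal S$ may be, and how regular $\Phi$ can be made.

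For almost complex structures, [NW] and [M] treated the class $C^{1+r}$, $r>0$. Hill and Taylor [HT1] treated $C^r\cap H^{s,p}$ with $0<r<s$, $r+s>1$ and $sp>2m$, which includes $C^r$ for $r>1/2$. In [HT2] they considered Lipschitz complex Frobenius structures. For $\ell=0$ they found a chart that is Hölder continuous of every order less than $1/2$, as are its derivatives along $\mathcal E$. They found a $C^1$ chart when $\mathcal S\in C^\rho$, $\rho>3/2$. For $\ell>0$ they needed in addition their Hypothesis V, that a frame for $\mathcal V$ extend to a commuting Lipschitz frame for $\mathcal E$.

For $\mathcal S\in C^\alpha$, $\alpha>1$, Gong [Go] obtained charts with an arbitrarily small loss. Yao [Y2], building on Street's theorem for $d=0$ [St], removed this loss in the Zygmund scale. The closest result to ours is in Yao's thesis [Y3, §1.1], and does not need Hypothesis V. For Lipschitz $\mathcal E$ it gives a chart of class $C^{2\alpha-1}$ when $\mathcal S\in C^\alpha$, $1/2<\alpha<1$, and of class $C^{1-\varepsilon}$ when $\mathcal S$ is Lipschitz or $C^1$.

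To describe our results we must say what involutivity means. For $f,g\in C^0\cap H^{1/2}_{\rm loc}$, the product $f\nabla g$ is the distribution $\psi\mapsto\langle\nabla g,f\psi\rangle$. As in [HT1] and [Y1], we call a bundle $\mathcal S$ of this class involutive if
$$
\theta([X,Y])=\sum_{i,j}\Bigl((\theta_iX^j)\frac{\partial Y^i}{\partial x_j}-(\theta_iY^j)\frac{\partial X^i}{\partial x_j}\Bigr)=0 \tag{1.3}
$$
for all sections $X,Y$ of $\mathcal S$ and $\theta$ of its annihilator, of class $C^0\cap H^{1/2}_{\rm loc}$. Mollification shows that Leibniz's rule holds for these products, so it suffices to test (1.3) on frames. It also shows that (1.3) is the usual almost everywhere condition when the frames have locally integrable derivatives. Our hypothesis is
$$
\mathcal E\in\operatorname{Lip},\qquad \mathcal S\in C^r\cap H^s,\qquad r\ge0,\quad s\ge\tfrac12,\quad (r,s)\ne(0,\tfrac12). \tag{1.4}
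$$
It holds, for example, if $\mathcal E$ is Lipschitz and $\mathcal S\in C^0\cap H^{1,q}$ for some $q>1$.

A homeomorphism (1.1) onto an open set will be called a *Frobenius chart* if it has two properties.

* The level sets of $v$ are the leaves of $\mathcal E$ in $\mathcal O$.
* On each leaf, $(t,w)$ belongs to $H^{1,p}_{\rm loc}$ for all $p<\infty$, and at almost every point its differential is invertible and takes $\mathcal S$ onto the span of (1.2).

Theorem 6.1 states that **Frobenius charts exist under (1.4)**. This extends the known range even for almost complex structures. Proposition A.1 shows that **the excluded pair $(r,s)=(0,1/2)$ is a true exception**: there is an involutive almost complex structure of class $C^0\cap H^{1/2}\cap H^{1,1}$ on $\mathbb C^2$ that, near certain points, has no holomorphic coordinates of any regularity.

Theorem 6.2 states that **there is no loss of regularity**. Under (1.4) the chart can be chosen so that
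$$
\mathcal S\in C^{k,\alpha}\ \Longrightarrow\ \Phi,\Phi^{-1}\in C^{k,\alpha},\qquad k\in\{0,1,2,\dots\},\quad 0\le\alpha\le1. \tag{1.5}
$$
Thus every Lipschitz structure has a bi-Lipschitz chart, and every $C^1$ structure has a $C^1$ chart. For $k\ge1$ and $0<\alpha<1$, (1.5) is due to Yao [Y2]. For $k=0$ and $\alpha>0$ we also show that the derivatives of $w$ along $\mathcal E$ have modulus of continuity $\delta^\alpha\log(1/\delta)$. Both conclusions are optimal.

We keep Malgrange's factorization $F=G\circ H$ of the leafwise coordinates, but construct $H$ differently. In [M] and [HT2], the intermediate structure $B$ is a rational function of $\nabla H$, composed with $H^{-1}$. This calls for Hölder bounds on $\nabla H$, and it costs regularity in the parameters. Here $H$ and $B$ are independent unknowns, $H$ rough and $B$ smooth, related by an equation that is linear in $\nabla H$. This equation can be solved for all small bounded coefficients. As in Kuranishi's method [Ku], involutivity enters only afterwards, through a Bianchi identity. The outcome is a local counterpart, in several variables, of the Ahlfors–Bers theorem [AB] on dependence on the Beltrami coefficient.

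Section 2 reduces the problem to a family of systems on a ball, one for each leaf. Section 3 constructs a parametrix, which §4 uses to solve these systems. Section 5 shows that the solutions are coordinates, and §6 proves the main theorems. The two appendices contain the examples.

We use the $L^q$-Sobolev spaces $H^{\sigma,q}$, with $H^s=H^{s,2}$; for their multiplier, embedding and mapping properties see [T, Chapter 13]. We set $C^{k,0}=C^k$, and write $C^{k+\alpha}=C^{k,\alpha}$ for $0<\alpha<1$. A bundle belongs to a given class if it has local frames in that class. The ball in $\mathbb R^n$ with center $x$ and radius $R$ is $U_R(x)$, and $U_R=U_R(0)$, $U=U_1$.

## 2. Restriction to the leaves

On $\mathbb R^n=\mathbb R^\ell\times\mathbb C^m$ write $x=(t,z)$ and
$$
\tau=(t,\bar z),\qquad L_j=\partial/\partial\tau_j\quad(1\le j\le\ell+m),\qquad \partial_a=\partial/\partial z_a\quad(1\le a\le m).
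$$
In §§2–6, a form is a combination of wedge products of the $d\tau_j$, with coefficients in $\mathbb C$ or $\mathbb C^m$, unless we say otherwise. If $A=(A^1,\dots,A^m)$ is a $\mathbb C^m$-valued form, put $A\cdot\partial g=\sum_aA^a\wedge\partial_ag$. For a 1-form $A=\sum A_j\,d\tau_j$, set
$$
D=\sum d\tau_j\wedge L_j,\qquad Z_j=L_j-A_j\cdot\partial,\qquad D_A=\sum d\tau_j\wedge Z_j=D-A\cdot\partial .
$$
Then $D_Az=-A$. For Lipschitz $A$ we have
$$
D_A^2=-N_A\cdot\partial,\qquad N_A=D_AA=\sum_{j<k}(Z_jA_k-Z_kA_j)\,d\tau_j\wedge d\tau_k. \tag{2.1}
$$

Now assume (1.4). We may suppose $r\le1/2$ and $s<1$. Take coordinates $(x,y)\in\mathbb R^n\times\mathbb R^d$, centered at a given point, in which $\mathcal S_0$ is spanned by the $L_j$. Near $0$, $\mathcal E$ has a unique frame $Y_1,\dots,Y_n$ that projects to $\partial/\partial x_1,\dots,\partial/\partial x_n$, and these Lipschitz fields commute. By Hartman's theorem ([Ha]; see [HT2, Propositions 2.1 and 2.3]), their flows commute, and
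$$
\Gamma(x,v)=e^{x_1Y_1}\circ\cdots\circ e^{x_nY_n}(0,v) \tag{2.2}
$$
is bi-Lipschitz near $0$, with $\partial\Gamma/\partial x_i=Y_i\circ\Gamma$.

Likewise $\mathcal S$ has a unique frame $X_j$ projecting to $L_j-\widetilde A_j\cdot\partial$, with $\widetilde A\in C^r\cap H^s$ and $\widetilde A(0)=0$. We put
$$
A(x,v)=\widetilde A(\Gamma(x,v)).
$$
Then $\Gamma$ carries $Z_j$ to $X_j$, and our task is to solve $D_AF=0$ for each $v$. Taking $\theta=dz_a+\sum_j\widetilde A^a_j\,d\tau_j$ in (1.3) gives
$$
X_j\widetilde A_k-X_k\widetilde A_j=0. \tag{2.3}
$$

This identity of distributions cannot simply be restricted to a leaf. We replace it by an approximation property, in the spirit of [Ha], [LTW] and [Y1]. There are two cases:

* **Case I:** $1<q_0\le2$, and $\|A\|_*=\|A\|_{L^\infty(U)}$.
* **Case II:** $q_0=1$, $0<r\le1/2$, and $\|A\|_*=\|A\|_{C^r(\overline U)}$.

We call $A$ *$\varepsilon$-admissible* if it is a uniform limit on $U$ of Lipschitz forms $A^{(i)}$ satisfying
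$$
\|A^{(i)}\|_*<\varepsilon,\qquad \|N_{A^{(i)}}\|_{L^{q_0}(U)}\to0. \tag{2.4}
$$
The set of $\varepsilon$-admissible forms is closed under uniform limits.

Let $J_\eta$ be a Friedrichs mollifier whose kernel is supported in the ball of radius $\eta$. The next lemma is a commutator estimate of the type used in [CET].

**Lemma 2.1.** *If $f,g\in C^0\cap H^s(\mathbb R^{n+d})$ and $1/2\le s<1$, then*
$$
\|(J_\eta f)(J_\eta\nabla g)-J_\eta(f\nabla g)\|_{L^1}=o(\eta^{2s-1}),\qquad \eta\to0 .
$$

*Proof.* Let $[f]_x^2$ be the integral of $|f(\xi)-f(\xi')|^2|\xi-\xi'|^{-n-d-2s}$ over the pairs $\xi,\xi'$ in the ball of radius $2\eta$ about $x$. For $\eta=1$, the value of the commutator at $x$ is bounded by a constant times the product of the $H^{1/2}$ norms of $f$ and $g$ on this ball. It is unchanged when constants are added to $f$ and $g$. Poincaré's inequality and scaling therefore give
$$
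|(J_\eta f)(J_\eta\nabla g)-J_\eta(f\nabla g)|(x)\le C\eta^{2s-1-n-d}\,[f]_x[g]_x . \tag{2.5}
$$
Now $\int[f]_x^2\,dx$ is at most $C\eta^{n+d}$ times the same double integral taken over $|\xi-\xi'|<4\eta$. Hence it is $o(\eta^{n+d})$, and the Cauchy–Schwarz inequality finishes the proof. ∎

**Proposition 2.2.** *Assume (1.4), set $q_0=2s$, and let $\varepsilon>0$. After a dilation of the $x$-coordinates, $A(\cdot,v)$ is $\varepsilon$-admissible for all sufficiently small $v$.*

*Proof.* Let $X_j^\eta$ be the section of $\mathbb C\mathcal E$ that projects to $L_j-(J_\eta\widetilde A_j)\cdot\partial$, and set
$$
R^\eta_{jk}=X_j^\eta J_\eta\widetilde A_k-X_k^\eta J_\eta\widetilde A_j .
$$
Near $0$, the coefficients of $X_j^\eta$ differ from the mollified coefficients of $X_j$ by $O(\eta^s)$ in $L^2$, while $\|\nabla J_\eta\widetilde A\|_{L^2}=o(\eta^{s-1})$. By (2.3) and Lemma 2.1, $\|R^\eta\|_{L^1}=o(\eta^{2s-1})$. Since $\|R^\eta\|_{L^\infty}=O(\eta^{-1})$, it follows that $R^\eta\to0$ in $L^{2s}$.

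As $\Gamma$ is bi-Lipschitz, also $R^\eta\circ\Gamma\to0$ in $L^{2s}$. So, along a sequence $\eta\to0$, we have $R^\eta\circ\Gamma(\cdot,v)\to0$ in $L^{2s}$ for almost every $v$. These functions are the coefficients of $N_{A^\eta}$, where $A^\eta=(J_\eta\widetilde A)\circ\Gamma(\cdot,v)$.

The $A^\eta$ are Lipschitz, are bounded in $C^r$, and converge uniformly to $A(\cdot,v)$. Since $A(0,0)=0$, replacing $x$ by $\lambda x$ gives $\|A^\eta\|_*<\varepsilon$ when $\lambda$, $v$ and $\eta$ are small. Thus $A(\cdot,v)$ is admissible for almost every small $v$, and then for every small $v$ by continuity. ∎

## 3. A parametrix on the ball

Let $\iota_j$ denote contraction with $L_j$, and put
$$
\vartheta=\sum_{j\le\ell}\iota_j\frac{\partial}{\partial t_j}+4\sum_a\iota_{\ell+a}\,\partial_a,
\qquad\text{so that}\qquad D\vartheta+\vartheta D=\Delta .
$$
Let $T_0$ be $\vartheta$ composed with the Newtonian potential. Its kernel is homogeneous of degree $1-n$, and for compactly supported $g$,
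$$
DT_0g+T_0Dg=g,\qquad \Delta T_0g=\vartheta g. \tag{3.1}
$$

We localize $T_0$ at the scale $\delta(x)=1-|x|$, which will allow us to iterate without shrinking $U$. Fix $\chi\in C_0^\infty(U)$, equal to 1 near $0$. Let $X$ be one of the spaces $H^{\sigma,q}$ with $1<q<\infty$, $L^q$ with $1\le q\le\infty$, or $C^\rho$ with $\rho>0$ not an integer. For $\mu\in\mathbb R$, let $X_\mu$ be the Banach space of distributions on $U$ with finite norm
$$
\|f\|_{X_\mu}=\sup_{x_0\in U}\ \delta(x_0)^{-\mu}\,\bigl\|\chi\,f(x_0+\delta(x_0)\,\cdot\,)\bigr\|_X .
$$
A finite covering argument shows that another choice of $\chi$ gives an equivalent norm. Local embeddings and product estimates therefore carry over to these spaces, the weights $\mu$ being added in products. Differentiation lowers both the order and the weight by one. We have $X_\mu\subset X_{\mu'}$ for $\mu'\le\mu$, and
$$
L_0^\infty=L^\infty(U),\qquad L^q(U)\subset L^q_{-n-1}. \tag{3.2}
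$$

**Lemma 3.1.** *There are linear operators $T$ and $K$ on forms on $U$ such that*
$$
DT+TD=I-K,\qquad DK=KD. \tag{3.3}
$$
*For all indices as above, they are bounded as follows:*
$$
T:H^{\sigma,q}_\mu\to H^{\sigma+1,q}_{\mu+1},\qquad T:C^\rho_\mu\to C^{\rho+1}_{\mu+1},\qquad K:H^{\sigma,q}_\mu\to C^\rho_\mu. \tag{3.4}
$$
*Moreover $\Delta Tg=\vartheta g$ and $\Delta Kg=0$ on $U_{1/20}$.*

*Proof.* Take a Whitney partition of unity $\varphi_i\ge0$ on $U$, with $\varphi_i$ supported in $U_{\delta_i/10}(x_i)$, where $\delta_i=\delta(x_i)$. Arrange that $x_0=0$ and that $\varphi_0=1$ on $U_{1/20}$. Take $\psi_i$ supported in $U_{\delta_i/4}(x_i)$ and equal to 1 on $U_{\delta_i/5}(x_i)$. We require that these balls have bounded overlap, and that the derivatives of order $j$ of $\varphi_i$ and $\psi_i$ be $O(\delta_i^{-j})$. Put
$$
Tg=\sum_i\varphi_iT_0(\psi_ig),\qquad 
Kg=\sum_i\bigl(\varphi_iT_0(D\psi_i\wedge g)-D\varphi_i\wedge T_0(\psi_ig)\bigr).
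$$
The first identity in (3.3) follows from (3.1), and the second follows from the first. On $U_{1/20}$ we have $Tg=T_0(\psi_0g)$ and $Kg=T_0(D\psi_0\wedge g)$, which gives the last assertion.

The kernel of $T$ is that of $T_0$ multiplied by $\Theta(x,x')=\sum\varphi_i(x)\psi_i(x')$. This factor equals 1 for $|x-x'|\le\delta(x)/20$ and vanishes for $|x-x'|\ge\delta(x)/2$. Its derivatives of order $j$ are $O(\delta(x)^{-j})$. The kernel of $K$ is formed in the same way from the first derivatives of $\Theta$, so it vanishes near the diagonal.

Rescale $U_{\delta(x_0)}(x_0)$ to $U$. Then the values of $Tg$ and $Kg$ on $U_{1/8}$ depend only on $g|_{U_{3/4}}$. Uniformly in $x_0$, $\delta(x_0)^{-1}T$ becomes a pseudodifferential operator of order $-1$, and $K$ becomes an operator with smooth kernel. This proves (3.4). ∎

## 4. The Newlander–Nirenberg theorem with $L^\infty$ dependence on the structure

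In this section we fix Case I or Case II, an integer $\kappa\ge1$, and $p\in[2n,\infty)$. In Case I we take $p$ so large that $1/q_0+1/p<1$. All Banach spaces are regarded as real, except in the proof of Lemma 4.4.

**Proposition 4.1.** *There exist $\varepsilon,R_0>0$ and a map*
$$
\mathcal F:\{A:\|A\|_{L^\infty(U)}<2\varepsilon\}\longrightarrow H^{1,p}(U_{R_0},\mathbb C^m)
$$
*of class $C^\kappa$, with bounded derivatives of order $\le\kappa$, such that $\mathcal F(0)=z$ and*
$$
D_A\mathcal F(A)=0\qquad\text{whenever $A$ is $\varepsilon$-admissible.}
$$

The proof occupies the rest of the section. We decrease $\varepsilon$ as needed; constants $C$ are independent of $\varepsilon$ and $A$. Let $\rho=\kappa+5/2$. The unknowns are a $\mathbb C^m$-valued function $h$ and a $\mathbb C^m$-valued 1-form $B$, small in the spaces
$$
h\in H^{1,p}_1,\qquad B\in C^\rho_0 .
$$
By Sobolev's embedding we may assume $|h|\le\delta/4$. Then
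$$
H(x)=(t,\zeta(x)),\qquad \zeta=z+h(x),
$$
maps $U$ into $U$. It is not required to be invertible.

Put $\omega_j=D_A(\tau_j\circ H)$. Thus $\omega_j=dt_j$ for $j\le\ell$, and $\omega_{\ell+a}=d\bar z_a+D_A\bar h_a$. For a form $g$, let $H^\#g$ be obtained by composing its coefficients with $H$ and replacing each $d\tau_j$ by $\omega_j$. Define
$$
E=D_A\zeta+H^\#B .
$$
For a $C^1$ function $g$, the chain rule gives
$$
D_A(g\circ H)=H^\#(D_Bg)+\sum_a\bigl((\partial_ag)\circ H\bigr)E^a. \tag{4.1}
$$
Our aim is therefore to achieve $E=0$ and $N_B=0$. We have $E=Dh+B+Q$, where
$$
Q=-A-A\cdot\partial h+\sum_j(B_j\circ H-B_j)\,d\tau_j+\sum_a(B_{\ell+a}\circ H)\,D_A\bar h_a. \tag{4.2}
$$
In place of the overdetermined system $E=0$, $N_B=0$, we solve
$$
h=-TQ,\qquad B=T(B\cdot\partial B)-KQ. \tag{4.3}
$$

**Lemma 4.2.** *For small $A\in L^\infty(U)$, the system (4.3) has a unique small solution $(h,B)\in H^{1,p}_1\times C_0^\rho$. The map $A\mapsto(h,B)$ is of class $C^\kappa$, and*
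$$
\|h\|_{H_1^{1,p}}+\|B\|_{C_0^\rho}\le C\|A\|_{L^\infty}.
$$

*Proof.* The derivatives of $B$ of order $j\le\kappa+2$ are bounded by $C\delta^{-j}\|B\|_{C^\rho_0}$, and $|h|\le C\delta\|h\|_{H^{1,p}_1}$. By Taylor's formula, $(h,B)\mapsto B\circ H$ is a $C^\kappa$ map into $L^\infty(U)$. Hence (4.2) defines a $C^\kappa$ map $(A,h,B)\mapsto Q\in L_0^p$. It vanishes at the origin, as does its derivative with respect to $(h,B)$. Also $B\mapsto B\cdot\partial B$ is a bounded quadratic map into $C^{\rho-1}_{-1}$. In view of (3.4), the implicit function theorem applies. ∎

**Lemma 4.3.** *If $A$ is $\varepsilon$-admissible, the solution of (4.3) satisfies $E=0$ and $N_B=0$.*

*Proof.* We choose exponents $\sigma\ge0$ and $q\in(1,2)$. In Case I, let $\sigma=0$ and $1/q=1/q_0+1/p$. In Case II, let $\sigma=r/2$ and choose $q$ so that $n(1-1/q)<\sigma$. We claim that for Lipschitz $A$ with $\|A\|_*<\varepsilon$,
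$$
e:=\|E\|_{H^{1-\sigma,q}_{-n}}+\|N_B\|_{C^{\rho-1}_{-n-1}}\le C\|N_A\|_{L^{q_0}(U)}. \tag{4.4}
$$
By Lemma 4.2, $E\in L^p_0$ and $N_B\in C^{\rho-1}_{-1}$ depend continuously on $A\in L^\infty(U)$. So the lemma follows on applying (4.4) to the sequence in (2.4).

*Step 1: regularity of $h$.* With $A$ and $B$ held fixed, the map $h\mapsto-TQ$ is a contraction of a ball of radius $C\varepsilon$ in $H_1^{1,p}$. Hence $h$ is the limit of the iterates of $0$. For $h$ in this ball, differentiating (4.2) and using $p\ge2q$ gives
$$
\|TQ\|_{H_1^{2,q}}\le C\|Q\|_{H_0^{1,q}}\le C\varepsilon\|h\|_{H_1^{2,q}}+C_A,
$$
where $C_A$ depends on the Lipschitz norm of $A$. So the iterates are bounded in $H_1^{2,q}$, and $h\in H_1^{2,q}$. Consequently $E\in H_0^{1,q}$ and $e<\infty$.

In Case II, since $H^{1,p}\subset C^r$ locally, we have in the same way
$$
\|TQ\|_{C_1^{1+r}}\le C\varepsilon\|h\|_{C_1^{1+r}}+C\varepsilon .
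$$
Thus in Case II,
$$
\|\nabla h\|_{L^\infty(U)}\le C\varepsilon. \tag{4.5}
$$

*Step 2: identities.* Let $P=B\cdot\partial B$, so that $N_B=DB-P$. Put
$$
W=DE-N_B=DQ+P .
$$
From (4.3) and (3.3) we obtain
$$
\begin{aligned}
E&=-DTQ+TP-KQ+Q=TW,\\
N_B&=DTP-KDQ-P=T(DN_B)-KW.
\end{aligned} \tag{4.6}
$$
Applying (2.1) to $D_B^2B$ gives the Bianchi identity
$$
DN_B=B\cdot\partial N_B-N_B\cdot\partial B. \tag{4.7}
$$
Next apply $D_A$ to $E=D_A\zeta+\sum_j(B_j\circ H)\,\omega_j$, which Step 1 permits. Using (2.1), and (4.1) with $g=B_j$, we find
$$
W=A\cdot\partial E+(H^\#N_B-N_B)+\sum_aE^a\wedge H^\#(\partial_aB)-W_0, \tag{4.8}
$$
where
$$
W_0=N_A\cdot\partial\zeta+\sum_j(B_j\circ H)\,N_A\cdot\partial(\tau_j\circ H).
$$

*Step 3: estimates.* We bound the four terms of (4.8) in $H^{-\sigma,q}_{-n-1}$, a space that contains $L^q_{-n-1}$.

The first term has norm at most $C\varepsilon e$. Indeed $L^\infty$ multiplies $L^q$, and in Case II, $C^r$ multiplies $H^{-\sigma,q}$ because $\sigma<r$.

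The second term is bounded pointwise by $Ce\,\delta^{-n-1}(\varepsilon+|\nabla h|+|\nabla h|^2)$. Since $p\ge2q$, its norm is at most $C\varepsilon e$.

The third term is bounded pointwise by $C\varepsilon\,\delta^{-1}|E|(1+|\nabla h|)$. In Case I we have $H^{1,q}\subset L^{q_0}$ locally, because $1/q-1/q_0=1/p<1/n$. Hölder's inequality then bounds its norm by $C\varepsilon e$. In Case II the same bound follows from (4.5).

Finally, $|W_0|\le C|N_A|(1+|\nabla h|)$. In Case I, Hölder's inequality and (3.2) bound its norm by $C\|N_A\|_{L^{q_0}(U)}$. In Case II we use (4.5), (3.2) and the local embedding $L^1\subset H^{-\sigma,q}$, valid by the choice of $q$.

Altogether,
$$
\|W\|_{H^{-\sigma,q}_{-n-1}}\le C\varepsilon e+C\|N_A\|_{L^{q_0}(U)} .
$$
By (4.7), $\|DN_B\|_{C^{\rho-2}_{-n-2}}\le C\varepsilon e$. Inserting these two bounds in (4.6) and using (3.4), we get $e\le C\varepsilon e+C\|N_A\|_{L^{q_0}(U)}$. As $e$ is finite, (4.4) follows for small $\varepsilon$. ∎

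It remains to integrate $B$. Let $V=U_{1/30}$. By (4.3) and the last assertion of Lemma 3.1,
$$
\Delta B=\vartheta(B\cdot\partial B)\quad\text{on }V. \tag{4.9}
$$
We use $(\tau,z)$ as linear coordinates on the complexification $\mathbb C^n$ of $\mathbb R^n$.

**Lemma 4.4.** *There is a bounded holomorphic map $(b,\xi)\mapsto G_b(\xi)\in\mathbb C^m$, defined for small 1-forms $b\in C^{5/2}(\overline V)$ and for $\xi$ in a ball about $0\in\mathbb C^n$, with $G_0=z$ and with the following property. If $B$ is small and satisfies (4.9) and $N_B=0$, then $D_BG_B=0$ at the real points of this ball.*

*Proof.* We first extend $B$ holomorphically, by the parameter trick (cf. [An]). Take a real $\chi_0\in C_0^\infty(V)$ with $\chi_0(0)=1$. For small $\xi\in\mathbb R^n$, the map $\phi_\xi(x)=x+\chi_0(x)\xi$ is a diffeomorphism of $\overline V$ that fixes $\partial V$. It transforms $\Delta,\vartheta,\partial$ into operators $\Delta^\xi,\vartheta^\xi,\partial^\xi$, whose coefficients extend holomorphically to small $\xi\in\mathbb C^n$. Consider the Dirichlet problem
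$$
\Delta^\xi\beta=\vartheta^\xi(\beta\cdot\partial^\xi\beta)\ \text{ in }V,\qquad \beta=b\ \text{ on }\partial V .
$$
Its linearization in $\beta$ at $(\xi,b,\beta)=0$ is the Dirichlet problem for $\Delta$. This is an isomorphism from $C^{5/2}(\overline V)$ to $C^{1/2}(\overline V)\times C^{5/2}(\partial V)$. So there is a unique small solution $\beta(\xi,b)$. It is holomorphic in $(\xi,b)$ and vanishes for $b=0$.

Put $\hat b(\xi)=\beta(\xi,b)(0)$. If $B$ solves (4.9) and $\xi$ is real, uniqueness gives $\beta(\xi,B)=B\circ\phi_\xi$. Hence $\hat B(\xi)=B(\xi)$.

Now solve
$$
\gamma'(\lambda)=-\sum_j\tau_j\,\hat b_j(\lambda\tau,\gamma(\lambda)),\qquad 0\le\lambda\le1,\qquad \gamma(1)=z,
$$
and set $G_b(\tau,z)=\gamma(0)$. This is holomorphic in $(b,\tau,z)$ near the origin, and $G_0=z$.

If $B$ satisfies (4.9) and $N_B=0$, the holomorphic fields $\hat Z_j=L_j-\hat B_j\cdot\partial$ commute. By the holomorphic Frobenius theorem they have, near $0$, a $\mathbb C^m$-valued first integral equal to $z$ on $\{\tau=0\}$. It is constant on the curves $(\lambda\tau,\gamma(\lambda))$, so it equals $G_B$. Thus $\hat Z_jG_B=0$ near $0$, and on the whole ball by analytic continuation. ∎

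*Proof of Proposition 4.1.* Let $(h,B)$ be given by Lemma 4.2. Choose $R_0$ so that the ball in Lemma 4.4 has radius greater than $3R_0$, and $\varepsilon$ so that $|h|<R_0$. Set
$$
\mathcal F(A)=G_B\circ H\quad\text{on }U_{R_0}.
$$
Since $G$ is holomorphic and $H^{1,p}(U_{R_0})$ is a Banach algebra, this is a smooth function of $(h,B)$, hence a $C^\kappa$ function of $A$. Its derivatives are bounded near $A=0$ by continuity, and $\mathcal F(0)=z$. For admissible $A$, Lemmas 4.3 and 4.4 and the identity (4.1) give $D_A\mathcal F(A)=0$. ∎

## 5. Structure of the solutions

Throughout this section $\|A\|_{L^\infty}$ is small, depending on $n$ and $p$, and $V'\Subset V$ are balls. By (3.1), $\chi u=T_0D(\chi u)$ for a function $u$ and a cutoff $\chi$. Using the Calderón–Zygmund inequality and absorbing the term $A\cdot\partial(\chi u)$, we get, for $u\in H^{1,p}(V)$,
$$
\|u\|_{H^{1,p}(V')}\le C\bigl(\|D_Au\|_{L^p(V)}+\|u\|_{L^p(V)}\bigr). \tag{5.1}
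$$

Also, $\vartheta D_A$ is a strongly elliptic operator in divergence form, so interior $L^p$ and Schauder theory apply [GM, Chapters 5 and 7]. If $A$ is continuous, $H^{1,2}$ solutions of $D_Au=0$ are locally in $H^{1,q}$ for all $q<\infty$. If $\|A\|_{C^r}\le1$ and $0<r<1$, then $u\in H^{1,2}(V)$ satisfies
$$
\|u\|_{C^{1+r}(V')}\le C\bigl(\|D_Au\|_{C^r(V)}+\|u\|_{L^\infty(V)}\bigr) \tag{5.2}
$$
whenever the right side is finite.

For merely continuous $A$, the inverse function theorem is not available. We replace it by an iteration over scales, modelled on the transformation theorem of [CN].

**Lemma 5.1.** *There is $\varepsilon_1>0$ with the following property. Suppose $F\in H^{1,p}(U_{R_0},\mathbb C^m)$, $D_AF=0$, $|A|\le\varepsilon_1$ and $|F-z|\le\varepsilon_1$. Then $\Psi=(t,F)$ is injective on $U_{R_0/4}$, and its differential is invertible almost everywhere there.*

*Proof.* Call $F$ *flat* on $U_R(x_0)$ if $|\Lambda\circ F-z|\le\eta R$ on this ball for some invertible complex affine map $\Lambda$ of $\mathbb C^m$. We claim that, for suitable $\lambda\le1/2$, $\eta<\lambda/2$ and $\varepsilon_1\le\eta$, flatness on $U_R(x_0)$ implies flatness on $U_{\lambda R}(x_0)$.

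We may assume $x_0=0$, $R=1$ and $\Lambda=I$. Then $u=F-z$ satisfies $D_Au=A$. By (5.1),
$$
\|u\|_{H^{1,p}(U_{3/4})}\le C\eta,\qquad\text{and hence}\qquad \|Du\|_{L^p(U_{3/4})}\le C\varepsilon_1. \tag{5.3}
$$
The function $g=u-T_0(1_{U_{3/4}}Du)$ is harmonic in $U_{3/4}$, and $\|u-g\|_{H^{1,p}(U_{3/4})}\le C\varepsilon_1$. So $|g|\le C\eta$ there, and $|Dg(0)|\le C\varepsilon_1$. Let $M$ be the matrix of $z$-derivatives of $g$ at $0$, so that $|M|\le C\eta$. By Taylor's formula,
$$
|(I+M)^{-1}(F-g(0))-z|\le C(\varepsilon_1+\eta\lambda^2)\quad\text{on }U_\lambda .
$$
The right side is at most $\eta\lambda$ if we choose first $\lambda$, then $\eta$, then $\varepsilon_1$ small. This proves the claim.

Taking also $\varepsilon_1\le\eta R_0/2$, we conclude that $F$ is flat on $U_R(x_0)$ for all $x_0\in U_{R_0/4}$ and $R=\lambda^jR_0/2$, $j\ge0$.

Let $x_0\ne x_1$ be points of $U_{R_0/4}$ with the same $t$-coordinate. Choose such an $R$ with $\lambda R\le|x_1-x_0|<R$. Then
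$$
|\Lambda F(x_1)-\Lambda F(x_0)|\ge(\lambda-2\eta)R>0 .
$$
Hence $\Psi$ is injective.

By (5.3), the mean of $|\partial(\Lambda F)/\partial z-I|^p$ over $U_{3R/4}(x_0)$ is at most $(C\eta)^p\le1/2$. So the set where $\partial F/\partial z$ is singular has no density points, and is a null set. Finally, the full differential of $F$ is $dF=(\partial F/\partial z)(dz+A)$, and $A$ is small. Thus $D\Psi$ is invertible wherever $\partial F/\partial z$ is. ∎

**Lemma 5.2.** *In the setting of Lemma 5.1, let $u\in H^{1,p}_{\rm loc}$ solve $D_Au=0$ on an open subset of $U_{R_0/4}$. Then, locally, $u$ is a holomorphic function of $F$.*

*Proof.* In this proof we use ordinary differential forms. By invariance of domain, $\Psi$ is a homeomorphism onto an open set. Put $g=u\circ\Psi^{-1}$. Almost everywhere, $du,dF_1,\dots,dF_m$ lie in the $m$-dimensional annihilator of the $Z_j$, so their wedge product vanishes. Since $p>n$, smooth approximation and Stokes' theorem give
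$$
\int u\,dF_1\wedge\dots\wedge dF_m\wedge\Psi^*d\psi=0
$$
for every test form $\psi$ of degree $n-m-1$ on the domain of $g$.

We may work in a ball, where the homeomorphism $\Psi$ has degree $\pm1$. The degree formula for change of variables extends to $H^{1,p}$ maps by the same approximation. It yields $\int g\,dw_1\wedge\dots\wedge dw_m\wedge d\psi=0$. Hence $\partial g/\partial t_j=\partial g/\partial\bar w_a=0$ in the sense of distributions. ∎

**Lemma 5.3.** *Let $\|A\|_{C^r(V)}\le1$, $0<r<1$, and $p\ge n/r$. Suppose*
$$
\|u\|_{C^{1+r}(V)}\le M,\qquad \|u\|_{L^\infty(V)}+\|D_Au\|_{L^\infty(V)}\le\eta\le\tfrac12 .
$$
*Then $|\nabla u|\le C_M\,\eta\log(1/\eta)$ on $V'$.*

*Proof.* Let $f=\chi u$, where $\chi\in C_0^\infty(V)$ equals 1 on $V'$. By (5.1), $\|\nabla f\|_{L^p}+\|D_Af\|_{L^\infty}\le C\eta$. Let $f=\sum_{j\ge0}f_j$ be a Littlewood–Paley decomposition, and fix $x_0\in V'$.

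The constant coefficient operator $D_{A(x_0)}$ has injective symbol on functions. So for $j\ge1$,
$$
\nabla f_j=k_j*D_{A(x_0)}f=k_j*\bigl(D_Af+(A-A(x_0))\cdot\partial f\bigr).
$$
Here $k_j=2^{jn}k(2^j\cdot)$, and $k$ lies in a bounded set of Schwartz functions as $x_0$ varies. By Hölder's inequality,
$$
|\nabla f_j(x_0)|\le C\eta+C\,2^{j(n/p-r)}\|\nabla f\|_{L^p}\le C\eta .
$$
The same bound is clear for $j=0$. We also have $|\nabla f_j|\le CM2^{-jr}$. Summing the smaller of the two bounds over $j$ gives the result. ∎

## 6. The complex Frobenius theorem

Assume (1.4). Take $\varepsilon$ small enough for §§4–5, and dilate as in Proposition 2.2. Define
$$
F(\cdot,v)=\mathcal F(A(\cdot,v)),\qquad \Phi(\Gamma(x,v))=(t,F(x,v),v), \tag{6.1}
$$
where $\Phi$ is considered for $|x|<R_0/4$ and small $v$. By Proposition 4.1, $D_AF=0$ for every $v$, $|F-z|\le C\varepsilon$, and
$$
\|F(\cdot,v)-F(\cdot,v')\|_{H^{1,p}(U_{R_0})}\le C\|A(\cdot,v)-A(\cdot,v')\|_{L^\infty(U)}. \tag{6.2}
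$$

Thus $\Phi$ is continuous. By Lemma 5.1 it is injective, hence a homeomorphism onto an open set, and its leafwise differential is invertible almost everywhere. Since $A$ is continuous, $F(\cdot,v)\in H^{1,q}_{\rm loc}$ for all $q<\infty$. The equation $D_AF=0$ says that the leafwise differential takes $\mathcal S$ into the span of (1.2), and so onto it wherever it is invertible. Together with Lemma 5.2, this proves our first main result.

**Theorem 6.1.** *Let $\mathcal S$ be a complex Frobenius structure with $\mathcal E$ Lipschitz. Assume that either*

1. *$\mathcal S$ is continuous and of class $H^s$ for some $s>1/2$, or*
2. *$\mathcal S$ is Hölder continuous and of class $H^{1/2}$.*

*Then every point has a neighborhood with a Frobenius chart $\Phi=(t,w,v)$. Every $H^{1,2}$ function on an open subset of a leaf in this neighborhood that is annihilated by $\mathcal S$ is locally a holomorphic function of $w$.*

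We turn to the regularity of the chart. Note that $C^{k,\alpha}$ bundles satisfy condition 1 automatically when $k+\alpha>1/2$.

**Theorem 6.2.** *In Theorem 6.1, assume also that $\mathcal S\in C^{k,\alpha}$, where $k\ge0$ is an integer, $0\le\alpha\le1$, and $k+\alpha>0$. Then $\Phi$ can be chosen so that $\Phi$ and $\Phi^{-1}$ are of class $C^{k,\alpha}$, and so that $\Phi$ is a $C^1$ diffeomorphism on each leaf. If $k=0$, then for every Lipschitz section $X$ of $\mathcal E$,*
$$
|Xw(\xi)-Xw(\xi')|\le C\,|\xi-\xi'|^\alpha\log\frac1{|\xi-\xi'|},\qquad |\xi-\xi'|\le\tfrac12. \tag{6.3}
$$

*Proof.* Take $r=\min(k+\alpha,1/2)$, $\kappa=k+1$ and $p\ge n/r$. If $k\ge1$, then $\mathcal E$ is of class $C^{k,\alpha}$, and $\Gamma$, being composed of flows of $C^{k,\alpha}$ fields, is a $C^{k,\alpha}$ diffeomorphism. If $k=0$, $\Gamma$ is bi-Lipschitz. In both cases $A\in C^{k,\alpha}$, and it suffices to study the map $(x,v)\mapsto(t,F,v)$.

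We may choose the dilation so that $\|A(\cdot,v)\|_{C^r}\le\varepsilon$. Since $D_A(F-z)=A$, (5.2) gives
$$
\|F(\cdot,v)-z\|_{C^{1+r}(U_{R_0/2})}\le C\varepsilon. \tag{6.4}
$$
So the maps $x\mapsto(t,F(x,v))$ are $C^1$ diffeomorphisms of $U_{R_0/2}$ onto their images, and are uniformly bi-Lipschitz.

*Regularity of $F$.* The map $v\mapsto A(\cdot,v)\in L^\infty(U)$ is of class $C^{k,\alpha}$. By Proposition 4.1,
$$
v\mapsto F(\cdot,v)\in H^{1,p}(U_{R_0})\quad\text{is of class }C^{k,\alpha}. \tag{6.5}
$$
For $X=L^p$ or $H^{1,p}$, write $u\in\mathcal C(X)$ if the map $(x',v)\mapsto u(\cdot+x',v)\in X(V)$ is of class $C^{0,\alpha}$, for each ball $V\Subset U_{R_0}$ and small $x'$. Let $u_\beta$ denote the derivative of $F$ with respect to $(x,v)$ of multi-index $\beta$. We show by induction on $|\beta|\le k$ that $u_\beta\in\mathcal C(H^{1,p})$ and
$$
D_Au_\beta=f_\beta:=\sum_{0<\gamma\le\beta}\binom\beta\gamma A^{(\gamma)}\cdot\partial u_{\beta-\gamma}, \tag{6.6}
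$$
where $A^{(\gamma)}$ is the derivative of $A$ of multi-index $\gamma$.

We first check that $u_\beta(\cdot,v)\in H^{1,p}_{\rm loc}$, that (6.6) holds, and that $v\mapsto u_\beta(\cdot,v)$ is $C^{0,\alpha}$ into $L^p_{\rm loc}$. If $\beta$ involves no $x$-derivative, all three follow from (6.5). Otherwise $u_\beta=\partial u_{\beta'}/\partial x_i$, and the third follows from the induction hypothesis. That hypothesis also gives $f_{\beta'}(\cdot,v)\in H^{1,p}_{\rm loc}$. Since $A\in C^1$ in this case, (5.1) applied to difference quotients of $u_{\beta'}$ gives the first two.

By induction, $f_\beta\in\mathcal C(L^p)$. So (5.1) bounds $u_\beta(\cdot,v)$ in $H^{1,p}_{\rm loc}$, locally uniformly in $v$, and therefore $u_\beta\in\mathcal C(L^p)$. Let primes and double primes denote the translates of $u_\beta,f_\beta,A$ for two values of $(x',v)$. Then
$$
D_{A'}(u'-u'')=f'-f''+(A'-A'')\cdot\partial u''. \tag{6.7}
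$$
Applying (5.1) once more, we get $u_\beta\in\mathcal C(H^{1,p})$. This completes the induction. As $H^{1,p}\subset C^0$, we conclude that $F\in C^{k,\alpha}$.

*Regularity of the inverse.* For $k\ge1$ this follows from (6.4) and the inverse function theorem. For $k=0$, (6.4) and (6.2) give
$$
|x-x'|\le2\,|(t,F(x,v))-(t',F(x',v'))|+C|v-v'|^\alpha ,
$$
which is the required estimate.

*Proof of (6.3).* Let $u=F(\cdot+x',v')-F(\cdot,v)$. By (6.4), $u$ is bounded in $C^{1+r}$. By (6.2), (6.4) and (6.7), both $u$ and $D_{A(\cdot,v)}u$ are $O\bigl((|x'|+|v-v'|)^\alpha\bigr)$ in $L^\infty$. Lemma 5.3 shows that $\nabla_xF$ has the modulus of continuity in (6.3). Finally, $Y_iw=(\partial F/\partial x_i)\circ\Gamma^{-1}$, and $\Gamma^{-1}$ is Lipschitz. ∎

For Lipschitz $\mathcal S$, the map $(w,v)$ is a Lipschitz fibration onto an open subset of $\mathbb C^m\times\mathbb R^d$. Almost everywhere, $\mathcal S$ is the inverse image of the span of the $\partial/\partial\bar w_a$. This gives [HT2, Proposition 6.1] without Hypothesis V, and with the standard structure on the base. The estimate (6.3) improves [HT2, Proposition 5.1]. It also improves [HT2, Proposition B.1], which gives the modulus $\delta(\log(1/\delta))^{1+a}$, $a>0$, for two-dimensional leaves.

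Yao [Y3] also allows $\mathcal E$ to be log-Lipschitz, and then obtains every Hölder exponent below $2\alpha-1$. Our method improves this as well.

**Proposition 6.3.** *Let $\mathcal S$ be a complex Frobenius structure of class $C^\alpha$, $1/2<\alpha<1$, with $\mathcal E$ log-Lipschitz. For each $\alpha'<\alpha$, every point has a Frobenius chart with $\Phi,\Phi^{-1}\in C^{\alpha'}$.*

*Proof.* By [Y1], the flows of the $Y_i$ still commute. For any $\beta<1$, the map (2.2) and its inverse are of class $C^\beta$ on a sufficiently small neighborhood of the origin. Using (2.5) with $s=1/2$ in the proof of Proposition 2.2, we now find $R^\eta=O(\eta^{2\alpha-1})$ uniformly. So, after a dilation, every $A(\cdot,v)$ with $v$ small is admissible in Case I. Since $A\in C^{\alpha\beta}$, the arguments above show that $(x,v)\mapsto(t,F,v)$ and its inverse are of class $C^{\alpha\beta}$. Hence $\Phi,\Phi^{-1}\in C^{\alpha\beta^2}$. ∎

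**Remark.** For Hölder structures outside $H^{1/2}$, the condition (1.3) is not defined in general, and Theorem 6.1 does not apply. Proposition 4.1 still gives a criterion. Let $A\in C^r$, for any $r>0$, with $A(0)=0$. If dilates of $A$ are $\varepsilon$-admissible for arbitrarily small $\varepsilon$, then (5.2) shows that $D_AF=0$ has a $C^1$ solution near $0$ with $\partial F/\partial z$ invertible. Conversely, given such an $F$, the equation $D_{A^\eta}J_\eta F=0$ defines smooth forms $A^\eta\to A$ with $N_{A^\eta}=0$, so such dilates are admissible in Case I. We recall that G. Uraltsev and L. Yao have announced in lectures a different, paradifferential criterion for $r>1/3$. We have not seen a written account of it.

## A. A counterexample of class $C^0\cap H^{1/2}$

The construction is suggested by the nonremovable Cantor sets of planar quasiregular mapping theory (cf. [As]).

**Proposition A.1.** *There are a Cantor set $\Sigma\subset\mathbb C$ and an almost complex structure on $\mathbb C^2$ with the following properties.*

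1. *It is of class $C^0\cap H^{1/2}_{\rm loc}\cap H^{1,1}_{\rm loc}$, is smooth off $\Sigma\times\mathbb C$, and satisfies (1.3).*
2. *If $V_1,V_2$ are open discs and $V_1$ meets $\Sigma$, then every function holomorphic for this structure on $(V_1\setminus\Sigma)\times V_2$ is independent of $z_1$.*

In particular, there are no continuous holomorphic coordinates near any point of $\Sigma\times\mathbb C$.

*Proof.* Let $r_k=4^{-k}(k+1)^{-2}$. For a word $I=(c_1,\dots,c_k)$ with $c_j\in\{\pm1/2,\pm i/2\}$, let $O_I$ be the closed disc of radius $r_k$ about $a_I=\sum c_jr_{j-1}$. The empty word gives the unit disc. The four discs $O_{Ic}$ are disjoint and lie within distance $3r_k/4$ of $a_I$. Put
$$
\Sigma=\bigcap_k\bigcup_{|I|=k}O_I,\qquad P_I=O_I\setminus\bigcup_cO_{Ic}.
$$
On $P_I$, the distance $d_\Sigma$ to $\Sigma$ lies between $r_k/64$ and $2r_k$. Since $\sum4^kr_k<\infty$, the set $\Sigma$ has zero length, and $1/d_\Sigma\in L^1_{\rm loc}$.

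Let $\nu$ be the probability measure on $\Sigma$ with $\nu(O_I)=4^{-|I|}$. Let $\chi\in C_0^\infty(\{|z|<1\})$ equal 1 for $|z|\le4/5$. On $\mathbb C\setminus\Sigma$ define
$$
\gamma(z)=\int\frac{d\nu(z')}{z-z'},\qquad 
\phi(z)=Mz+\sum_I(|I|+1)^3\,\chi\Bigl(\frac{z-a_I}{r_{|I|}}\Bigr)(z-a_I),
$$
$$
\omega=d\phi+\gamma\,dz=\omega_1\,dz+\omega_2\,d\bar z .
$$
The sum is locally finite. The form $\omega$ is smooth and closed, and
$$
\int_{\partial O_I}\omega=2\pi i\,4^{-|I|}. \tag{A.1}
$$

Let $z\in P_I$, $|I|=k$. Splitting $\Sigma$ according to the smallest disc that a point shares with $z$, we get
$$
|\gamma|+r_k|\gamma'|\le C\sum_{j\le k}4^{-j}/r_j\le C(k+1)^3 .
$$
Only $I$ and its initial segments contribute to $\phi$ on $P_I$, and the proper initial segments contribute linear functions. So, with constants independent of $M$,
$$
\omega_1=M+\tfrac14k^4+O((k+1)^3),\qquad |\omega_2|+r_k|\nabla\omega_1|+r_k|\nabla\omega_2|\le C(k+1)^3 .
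$$
Fix $M$ large, and put $\mu=\omega_2/\omega_1$ and $b=1/\omega_1$. Then $|\mu|\le1/2$, both functions extend continuously by $0$ to $\Sigma$, and $|\nabla\mu|+|\nabla b|\le C/d_\Sigma$.

Almost every horizontal or vertical line misses $\Sigma$, so $\mu,b\in H^{1,1}_{\rm loc}$. For $f=\mu$ or $b$, we have $|f(z)-f(z')|\le C\min(1,|z-z'|/d_\Sigma(z))$. Hence
$$
\int\frac{|f(z)-f(z')|^2}{|z-z'|^3}\,dA(z')\le\frac C{d_\Sigma(z)},
$$
where $dA$ is area measure. Thus $\mu,b\in H^{1/2}_{\rm loc}$.

Let $\mathcal S$ be spanned by
$$
Z_1=\frac{\partial}{\partial\bar z_1}-\mu(z_1)\frac{\partial}{\partial z_1},\qquad 
Z_2=\frac{\partial}{\partial\bar z_2}-b(z_1)\frac{\partial}{\partial z_1}.
$$
This is an almost complex structure because $|\mu|<1$. Off $\Sigma\times\mathbb C$, its annihilator is spanned by the closed forms $\omega+d\bar z_2$ and $dz_2$. So it is involutive almost everywhere. Since the coefficients are in $H^{1,1}_{\rm loc}$, (1.3) holds. This proves the first assertion.

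Let $Z_1u=Z_2u=0$ on $(V_1\setminus\Sigma)\times V_2$. By ellipticity, $u$ is smooth there. Fix a point of $V_2$, which we take to be $0$, and $\varrho>0$ with $\{|z_2|\le2\varrho\}\subset V_2$. We claim that, for a piecewise smooth path $c:[0,1]\to V_1\setminus\Sigma$,
$$
\int_c\omega=0\ \text{ and }\ \int_c|\omega|\le\varrho/2\quad\Longrightarrow\quad u(c(0),0)=u(c(1),0). \tag{A.2}
$$

We use the Gaussian argument of Baouendi and Treves [BT]. Let $\xi(s)$ be the integral of $\omega$ over $c|_{[0,s]}$. The functions
$$
f(s,z)=u(c(s),z),\qquad e_\lambda(s,z)=\frac\lambda\pi\,e^{-\lambda z(\bar z+\xi(s))}
$$
are both annihilated by $\partial/\partial s-\xi'(s)\,\partial/\partial\bar z$. Take $\psi\in C_0^\infty(V_2)$ equal to 1 for $|z|\le\varrho$. Then
$$
\frac d{ds}\int\psi fe_\lambda\,dA=-\xi'(s)\int\frac{\partial\psi}{\partial\bar z}\,fe_\lambda\,dA=O\bigl(\lambda e^{-\lambda\varrho^2/2}\bigr).
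$$
At $s=0$ and $s=1$, $e_\lambda$ is an approximate identity. Letting $\lambda\to\infty$ proves (A.2).

Choose $O_I\subset V_1$ with $k=|I|$ large, and a point $a\in P_I$. For each $j>k$, go from $a$ to the boundary of a disc $O_{I'}\subset O_I$ with $|I'|=j$, once around that boundary, and back. We can do this along a loop in $O_I\setminus\Sigma$ on which
$$
\int|\omega|\le C\sum_{i\ge k}(i+1)^4r_i<\varrho/4 .
$$
By (A.1), the integral of $\omega$ over this loop is $2\pi i\,4^{-j}$.

Near $a$, the primitive $\xi=\int_a\omega$ is a coordinate in which $u(\cdot,0)$ is holomorphic. For large $j$, continue the loop by a short arc to the point $a_j$ where $\xi=-2\pi i\,4^{-j}$. By (A.2), $u(a_j,0)=u(a,0)$. Since $a_j\to a$ and $a_j\neq a$, the function $u(\cdot,0)$ is constant near $a$. As $V_1\setminus\Sigma$ is connected, it is constant there by analytic continuation. ∎

## B. Optimality of the regularity

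Let $\Omega$ be a neighborhood of $0$ in $\mathbb C_z\times\mathbb R_y$. Let $\mathcal S$ be spanned by $\partial/\partial\bar z-A\,\partial/\partial z$, with $|A|<1$. The leaves are the planes $y=\text{const}$.

Suppose first that $A$ depends only on $y$. If $(w,v)$ is a Frobenius chart and $\psi(z)$ is a test function, then
$$
A(y)\int w\,\frac{\partial\psi}{\partial z}\,d^2z=\int w\,\frac{\partial\psi}{\partial\bar z}\,d^2z .
$$
We can choose $\psi$ so that the left integral is nonzero at $y=0$. Hence $A$ is at least as regular as $w$ near $0$, and (1.5) cannot be improved.

For (6.3) we use a logarithmic example, akin to those of [Y2] and [Y3] for $\alpha>1$.

**Proposition B.1.** *For each $\alpha\in(0,1]$ there is such a structure, of class $C^{0,\alpha}$ and satisfying (1.4), with the following property. For no Frobenius chart near $0$ does $\partial w/\partial z$ have modulus of continuity $o(\delta^\alpha\log(1/\delta))$.*

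*Proof.* Let $\varrho^2=|z|^2+y^2$ and $F=z+|y|^\alpha z\log\varrho^2$. Then
$$
F_{\bar z}=|y|^\alpha z^2/\varrho^2,\qquad F_z=1+|y|^\alpha\bigl(\log\varrho^2+|z|^2/\varrho^2\bigr).
$$
Near $0$, the function $A=F_{\bar z}/F_z$ satisfies $|A|\le C|y|^\alpha$ and $|\nabla A|\le C|y|^{\alpha-1}$. So $A\in C^{0,\alpha}\cap H^{1,q}$ for some $q>1$, and (1.4) holds.

Each $F(\cdot,y)$ is a smooth diffeomorphism of a fixed small disc, with $F(0,y)=0$. For any Frobenius chart we therefore have $w(\cdot,y)=g_y\circ F(\cdot,y)$, with $g_y$ holomorphic and injective. Since $w_z/F_z=g_y'\circ F$, Cauchy's formula gives, for a small fixed $c>0$,
$$
g_y'(0)=\frac1{2\pi i}\int_{|z|=c}\frac{w_z}{F_z}\,\frac{dF}F .
$$
On this circle, $F-z$ and its first $z$- and $\bar z$-derivatives are $O(|y|^\alpha)$.

Put $\lambda(y)=|y|^\alpha\log(1/|y|)$, and suppose that $w_z(z,y)-w_z(z,0)=o(\lambda(y))$ uniformly for $|z|\le c$. Then the formula gives $g_y'(0)=g_0'(0)+o(\lambda(y))$. But $w_z(0,y)=g_y'(0)(1-2\lambda(y))$, so
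$$
w_z(0,y)-w_z(0,0)=-2g_0'(0)\lambda(y)+o(\lambda(y)).
$$
This forces $g_0'(0)=0$, contradicting the injectivity of $g_0$. ∎
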